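\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmext}{Theorem}
\renewcommand{\thethmext}{\Alph{thmext}}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm{e}}
\newcommand{\ee}{\varepsilon}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\ssum}[1]{\sum_{\substack{#1}}}
\newcommand{\ov}{\overline}
\newcommand{\pll}{\preccurlyeq}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
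\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}

\title[The Bombieri--Vinogradov theorem beyond $x^{1/2}$]{Balanced convolutions in arithmetic progressions,\\ and the Bombieri--Vinogradov theorem beyond $x^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a power-saving estimate for the distribution, in a fixed residue class, of the convolution of two arbitrary sequences which are each about as long as the modulus. The estimate holds on average over moduli without small prime factors, and in particular over prime moduli. It rests on a bound for Kloosterman fractions weighted by any number of arbitrary functions of linear forms.

Together with work of Bombieri, Fouvry, Friedlander, Iwaniec and Maynard, this shows that for a fixed residue class the Bombieri--Vinogradov theorem holds up to level $x^{1/2+\delta}$, for some absolute $\delta>0$. All moduli are included, the error terms are summed in absolute value, and any power of $\log x$ is saved.
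\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many questions on shifted primes depend on how large $Q$ may be taken in the estimate
\begin{equation}\label{eq:BV}
\ssum{q\le Q\\(q,a)=1}\Big|\pi(x;q,a)-\frac{\pi(x)}{\varphi(q)}\Big|\ll_{a,A}\frac{x}{(\log x)^A},
\end{equation}
where $a\neq0$ is a fixed integer and $A>0$ is arbitrary. The Bombieri--Vinogradov theorem allows $Q=x^{1/2}(\log x)^{-B}$ with $B=B(A)$, and the generalized Riemann hypothesis gives the same exponent $1/2$. The Elliott--Halberstam conjecture predicts that every exponent less than $1$ is admissible. We show here that some exponent greater than $1/2$ is admissible.

\subsection{Primes in arithmetic progressions to large moduli}

Linnik's dispersion method is known to reach beyond $x^{1/2}$ once~\eqref{eq:BV} is weakened. One possibility is to remove the absolute values. This is enough for the Titchmarsh divisor problem, and was achieved by Fouvry~\cite{F85} and by Bombieri, Friedlander and Iwaniec~\cite{BFI1}. Drappeau~\cite{Dr} obtained a power saving in that setting, assuming the generalized Riemann hypothesis. Another possibility is to keep the absolute values and accept a small saving.

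\begin{thmext}[Bombieri--Friedlander--Iwaniec \cite{BFI2,BFI3}]\label{thmA}
For $a\ne0$, $\delta>0$ and $Q=x^{1/2+\delta}$,
\[ \ssum{Q\le q\le 2Q\\(q,a)=1}\Big|\pi(x;q,a)-\frac{\pi(x)}{\varphi(q)}\Big|\ll_a \delta^2\frac{x}{\log x}+\frac{x(\log\log x)^{O(1)}}{(\log x)^3}. \]
\end{thmext}

A third possibility is to keep only moduli that factor in a suitable way. Zhang~\cite{Zh} and the Polymath project~\cite{Po} treated moduli without large prime factors. Maynard needs only one divisor of convenient size.

\begin{thmext}[Maynard {\cite[Corollary~1.2]{Ma}}]\label{thmB}
Let $0<\delta<1/42$ and $0<\nu<(1-42\delta)/4$. Then~\eqref{eq:BV} holds with $Q=x^{1/2+\delta}$, and an implied constant depending also on $\nu$, if the sum is restricted to the moduli having a divisor $d$ with
\[ x^{2\delta+\nu}<d<\min\big(x^{1/10-7\delta/5-\nu},\,x^{1/2-19\delta-\nu}\big). \]
\end{thmext}

Theorem~\ref{thmB} leaves out a positive proportion of the moduli, including all the primes beyond $x^{1/2}$. Our main result needs none of these three concessions.

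\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ such that, for every integer $a\neq0$, every $A>0$ and all $x\ge2$,
\[ \ssum{q\le x^{1/2+\delta}\\(q,a)=1}\Big|\pi(x;q,a)-\frac{\pi(x)}{\varphi(q)}\Big|\ll_{a,A}\frac{x}{(\log x)^A}. \]
\end{theorem}

Markov's inequality gives the following at once.

\begin{coro}
Fix $a\ne0$ and $A>1$, and let $1\le Q\le\frac12x^{1/2+\delta}$. For all but $O(Q(\log x)^{-A})$ of the moduli $q\in(Q,2Q]$ coprime to $a$, and in particular for almost all primes in that interval,
\[ \pi(x;q,a)=\frac{\pi(x)}{\varphi(q)}\Big\{1+O\big((\log x)^{-A}\big)\Big\}. \]
\end{coro}

The value of $\delta$ given by the proof is very small, and we have not tried to optimize it. As in Theorems~\ref{thmA} and~\ref{thmB}, the residue class is fixed. We do not obtain a maximum over $a$ inside the sum.

There has recently been much progress on shifted primes and on correlations of divisor functions by means of dilation graphs~\cite{OA,Wa,Lic}. Those arguments use small prime factors of the variables, and the integers lacking such factors limit the saving to a bounded power of $\log x$. We do not use their results, nor any zero-free region beyond the classical one.

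\subsection{Balanced convolutions}

For a finitely supported arithmetic function $f$ and $(b,q)=1$, put
\[ \Delta(f;q,b):=\sum_{n\equiv b\md q}f(n)-\frac1{\varphi(q)}\sum_{(n,q)=1}f(n). \]
Combinatorial identities reduce~\eqref{eq:BV} to bounds for $\Delta(f;q,a)$ where $f$ is a convolution. The proof of Theorem~\ref{thmA} has two principal exceptional cases: five factors of size about $x^{1/5}$, and four factors of size about $x^{1/4}$. Maynard settled the first for all moduli, and pointed out in~\cite[Section~3]{Ma} that the second is what stands in the way of Theorem~\ref{thm:main}.

Grouping the four factors in pairs gives a convolution of two sequences of length about $x^{1/2}$. When one of two sequences is a little longer than the modulus, the dispersion method applies (see Fouvry and Radziwi\l\l~\cite{FR}). When both are shorter than the modulus, the diagonal terms are too large, and the known remedy~\cite{Zh,Po,Ma} uses a small factor of the modulus. We treat the moduli that have no such factor. Let $P^-(q)$ denote the least prime factor of $q$.

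\begin{theorem}\label{thm:balanced}
There is an absolute constant $\eta>0$ with the following property. Let $Q\ge2$ and $0<|a|\le Q^\eta$, and let $(\alpha_m)$, $(\beta_n)$ be complex sequences bounded by $1$ and supported on $[1,Q^{1+\eta}]$. Then
\[ \ssum{Q<q\le2Q\\P^-(q)>Q^{1/10}}|\Delta(\alpha*\beta;q,a)|\ll Q^{2-\eta}. \]
\end{theorem}

Nothing is assumed about the sequences apart from their size. Theorem~\ref{thm:balanced} is therefore an estimate for the equation $mn-qr=a$ in four variables of comparable size, three of which carry general coefficients.

\section{Overview}

Suppose for this discussion that $a=1$, that $m$, $n$ and the prime $q$ are all of size $Q$, and that $\sum\beta_n=0$. Given bounded coefficients $\xi_q$, we need cancellation, for most $m$, in
\[ G(m)=\sum_qF_m(q),\qquad F_m(q)=\xi_q\sum_{mn\equiv1\md q}\beta_n. \]
Expanding $|G(m)|^2$ gives a sum over pairs $q,q'$. We keep only the pairs with $q'\equiv\ell q\md m$, where $\ell$ has size $V$, a small power of $Q$. This loses nothing for most $m$, because the non-principal characters modulo $m$ have cancellation over $\ell$. We then write $\ell q-q'=vm$ and eliminate $m$. If $n$ and $n'$ are the variables attached to $q$ and $q'$, the conditions become
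\begin{equation}\label{eq:sketch}
qy-q'n=v,\qquad \ell q\equiv q'\md v,\qquad \ell n'\equiv y\md{q'}.
\end{equation}
Here $v$ has size $V$, and the second condition essentially determines $\ell$.

This step is modelled on the amplification and divisor switching of Duke, Friedlander and Iwaniec~\cite{DFI}. Their amplifier is a square, which would lead to $\ell'q'\equiv\ell q$. By giving up positivity and using a single multiplier, we obtain in~\eqref{eq:sketch} \emph{all} pairs of vectors $(q,q')$, $(n,y)$ with determinant of size $V$. The resulting bipartite graph is locally dense. Its vertices carry the coefficients $\xi_q\ov{\xi_{q'}}$ and $\beta_n$, and its edges carry $\ov{\beta_{n'}}$. Graphs on vectors of small determinant also appear, with other weights, in~\cite{OA,Lic}.

Two applications of the Cauchy--Schwarz inequality remove the vertex coefficients and leave a sum over cycles of length four. The four values of $n'$ along a cycle are linear forms, with small coefficients, in the same two large variables. If the multipliers $\ell$ on the four edges were independent of these variables, averaging over one of them would give the required cancellation. Their actual dependence is expressed by Kloosterman fractions, and is controlled by the following result.

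\begin{theorem}\label{thm:fractions}
Let $k\ge1$, $c_k:=2^{-2k-7}$ and $B\ge2$. Let $L_1,\dots,L_k$ be linear forms in two variables, whose coefficients are integers of absolute value at most $B^{c_k}$. Let $f_1,\dots,f_k:\Z\to\mathbf C$ be bounded by $1$. For every integer $h$ with $0<|h|\le B^{c_k}$,
\[ \ssum{1\le m,n\le B\\(m,n)=1}\e\Big(\frac{h\ov m}{n}\Big)\prod_{i=1}^kf_i(L_i(m,n))\ll_kB^{2-c_k}. \]
\end{theorem}

For the two forms $m$ and $n$, this is the theorem of Duke, Friedlander and Iwaniec~\cite{DFI}, later improved by Bettin and Chandee~\cite{BC}. Their exponents are far better than ours, but we need ten forms. Our proof inserts a nearly constant divisor-type weight, in the manner of the Tur\'an--Kubilius inequality. It then removes the $f_i$ by Cauchy--Schwarz, as in the work of Gowers~\cite{Go} and Green and Tao~\cite{GT}, and ends with Weil's bound.

Section~\ref{sec:lemmas} collects some lemmas. We prove Theorem~\ref{thm:fractions} in Section~\ref{sec:fractions} and Theorem~\ref{thm:balanced} in Section~\ref{sec:convo}. These proofs need nothing deeper than Weil's bound and the large sieve. In Section~\ref{sec:primes} we deduce Theorem~\ref{thm:main}. The estimates quoted there depend on Deligne's work and on the bounds of Deshouillers and Iwaniec~\cite{DI}.

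\subsection*{Notations}

We write $\e(t)=\e^{2\pi it}$ and $\widehat w(\xi)=\int w(t)\e(-\xi t)\,\mathrm dt$. The notation $n\sim N$ means $N<n\le2N$. A bar over an integer denotes its inverse to the modulus indicated by the context, and any other bar denotes complex conjugation. The letter $\ee$ stands for an arbitrarily small positive number, on which implied constants may depend.

\section{Lemmas}\label{sec:lemmas}

The first lemma follows from Weil's bound~\cite[Corollary~11.12]{IK}, on cutting the sum into $O(B/\lambda)$ pieces of at most $\lambda$ terms and completing each piece.

\begin{lemma}\label{lem:weil}
Let $b,h$ be integers, let $\lambda\le B$ and $r$ be coprime positive integers, and let $I$ be an interval of length at most $B$. Then
\[ \ssum{n\in I,\ (n,\lambda)=1\\n\equiv b\md r}\e\Big(\frac{h\ov n}{\lambda}\Big)\ll B^{1+\ee}\lambda^{-1/2}(h,\lambda)^{1/2}. \]
\end{lemma}

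The second is the box norm inequality, which results from $k$ applications of the Cauchy--Schwarz inequality (see~\cite[Appendix~B]{GT}). Let $\cC$ denote complex conjugation. For $\omega\in\{0,1\}^k$ we put $|\omega|=\sum\omega_i$ and $t^\omega=(t_1^{\omega_1},\dots,t_k^{\omega_k})$, where the superscripts are indices.

\begin{lemma}\label{lem:box}
Let $\Phi,g_1,\dots,g_k$ be functions of $t\in\{1,\dots,H\}^k$. Suppose that $|g_i|\le1$ and that $g_i$ does not depend on $t_i$. Then
\[ \Big|H^{-k}\sum_t\Phi(t)\prod_{i=1}^kg_i(t)\Big|^{2^k}\le H^{-2k}\sum_{t^0,t^1}\ \prod_{\omega\in\{0,1\}^k}\cC^{|\omega|}\Phi(t^\omega). \]
\end{lemma}

The third says that short character sums are rarely large. This use of the large sieve goes back to Linnik's work on the least quadratic non-residue.

\begin{lemma}\label{lem:large}
Let $V\ge2$, $1\le R\le V^K$ and $|c_\ell|\le1$. The number of primitive characters $\psi$ of conductor at most $R$ with $|\sum_{\ell\le2V}c_\ell\psi(\ell)|\ge V^{19/20}$ is $O_K((R^2V)^{1/9})$.
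\end{lemma}

\begin{proof}
Let $j\ge1$ be the least integer with $V^j\ge R^2$, and let $Z$ be the number to be bounded. The large sieve~\cite[Theorem~7.13]{IK}, applied to the $j$-th power of the sum, gives
\[ ZV^{19j/10}\ll(R^2+(2V)^j)\sum_{n\le(2V)^j}\tau_j(n)^2\ll_KV^{2j+\ee}. \]
The claim follows since $V^j\le R^2V$.
\end{proof}

The last lemma allows us to discard thin sets.

\begin{lemma}\label{lem:trivial}
Let $a\neq0$ and $1\le Q\le x$. If $|f|\le\tau_{14}$ and $f$ is supported on a set of $Z$ integers in $[1,2x]$, then
\[ \sum_{q\sim Q,\ (q,a)=1}|\Delta(f;q,a)|\ll_a(xZ)^{1/2}(\log2x)^{O(1)}+Q. \]
\end{lemma}

\begin{proof}
The sum is $\ll_a Q+\sum_{n\ne a}|f(n)|\tau(|n-a|)$. Now use the Cauchy--Schwarz inequality and the usual bounds for moments of divisor functions.
\end{proof}

\section{Kloosterman fractions weighted by functions of linear forms}\label{sec:fractions}

In this section we prove Theorem~\ref{thm:fractions}. Implied constants may depend on $k$, and we may assume that $B$ is large. Put
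\[ H:=\lfloor B^{2^{-k-6}}\rfloor, \]
and let $\cP$ be the set of primes $p\sim H^4$. For $\bz=(m,n)\in\Z^2$, let $F(\bz):=\prod_if_i(L_i(\bz))$. Let $K(\bz):=\e(h\ov m/n)$ if $1\le m,n\le B$ and $(m,n)=1$, and $K(\bz):=0$ otherwise. The sum to be estimated is $S=\sum_\bz F(\bz)K(\bz)$.

\subsection{Inserting a divisibility condition}

Define
\[ \varrho(\bz):=\#\{(j,p):\ 1\le j\le H,\ p\in\cP,\ p\mid m+jn\},\qquad \varrho_0:=H\sum_{p\in\cP}\frac1p\gg\frac H{\log B}. \]
The condition $p\mid m+jn$ holds at $B^2/p+O(B)$ integer points of $[1,B]^2$. For distinct pairs $(j,p)$ and $(j',p')$, both conditions hold at $B^2/(pp')+O(B)$ points. This is true also when $p=p'$, because then $j\not\equiv j'\md p$. Hence
\[ \sum_{\bz\in[1,B]^2}(\varrho(\bz)-\varrho_0)^2\ll B^2\varrho_0+BH^{10}\ll B^2\varrho_0, \]
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:TK}
S=\frac1{\varrho_0}\sum_{j\le H}S_j+O(B^2\varrho_0^{-1/2}),\qquad S_j:=\sum_{p\in\cP}\ \sum_{\bz:\ p\mid m+jn}F(\bz)K(\bz).
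\end{equation}
Fix $j$, and sort the terms of $S_j$ according to the complementary divisor $\lambda=(m+jn)/p$. Thus
\[ S_j=\sum_{1\le\lambda\le2B/H^3}\ \sum_\bz F(\bz)K_\lambda(\bz),\qquad K_\lambda(\bz):=K(\bz)\one_{(m+jn)/\lambda\in\cP}. \]
We note the trivial bound
\begin{equation}\label{eq:trivK}
\sum_{\lambda,\bz}|K_\lambda(\bz)|\ll B^2.
\end{equation}

\subsection{Removing the coefficients}

For each $i$, choose a non-zero vector $\bu_i=(u_i,u_i')\in\Z^2$ with $L_i(\bu_i)=0$ and $|u_i|,|u_i'|\le H$. For all but at most $k$ values of $j$ we have
\begin{equation}\label{eq:goodj}
u_i+ju_i'\ne0\qquad(1\le i\le k).
\end{equation}
For the exceptional values we use~\eqref{eq:trivK}, so assume from now on that~\eqref{eq:goodj} holds.

Replace $\bz$ by $\bz+\lambda\sum_it_i\bu_i$, and average over $t\in\{1,\dots,H\}^k$. The coordinates of the shift are at most $2kB/H\le B$ in absolute value. Only pairs $(\lambda,\bz)$ with $\bz\in[-B,2B]^2$ and $\lambda\mid m+jn$ can therefore contribute, and there are $O(B^2\log B)$ of these. For each such pair, the factor involving $f_i$ does not depend on $t_i$. By H\"older's inequality and Lemma~\ref{lem:box}, followed by a translation of $\bz$,
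\begin{equation}\label{eq:holder}
|S_j|^{2^k}\ll(B^2\log B)^{2^k-1}H^{-2k}\sum_{t^0,t^1}|\cR(t^1-t^0)|,
\end{equation}
where
\[ \cR(t):=\sum_{\lambda,\bz}\ \prod_{\omega\in\{0,1\}^k}\cC^{|\omega|}K_\lambda(\bz+\lambda\bw_\omega),\qquad \bw_\omega=(w_\omega,w'_\omega):=\sum_i\omega_it_i\bu_i. \]
By~\eqref{eq:trivK} we always have $\cR(t)\ll B^2$. By~\eqref{eq:goodj}, all but a proportion $O(1/H)$ of the pairs $(t^0,t^1)$ give a vector $t=t^1-t^0$ for which
\begin{equation}\label{eq:goodt}
w_\omega+jw_\omega'\ne0\qquad(\omega\ne0).
\end{equation}

\subsection{Estimation of $\cR(t)$}

We show that $\cR(t)\ll B^2/H$ when~\eqref{eq:goodt} holds. In a non-zero term we have $m+jn=p\lambda$ with $p\in\cP$, and we take $p,\lambda,n$ as the summation variables. Write $\bz+\lambda\bw_\omega=(m_\omega,n_\omega)$. Then
\[ n_\omega=n+\lambda w'_\omega,\qquad m_\omega+jn_\omega=p_\omega\lambda,\qquad p_\omega:=p+w_\omega+jw'_\omega. \]
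We need only consider those $p$ for which every $p_\omega$ lies in $\cP$. By~\eqref{eq:goodt}, $p_\omega\ne p$ for $\omega\ne0$. Put $r:=\prod_\omega p_\omega$. For each $p$ there are $O(B/H^7)$ values of $\lambda$ with $(\lambda,r)>1$, and these contribute $O(B^2/H^3)$ in all.

Now fix $p$ and $\lambda$ with $(\lambda,r)=1$. The conditions $(m_\omega,n_\omega)\in[1,B]^2$ define an interval $I$ of values of $n$, of length at most $B$. The condition that $m_\omega$ and $n_\omega$ be coprime is equivalent to $(n,\lambda)=(n_\omega,p_\omega)=1$. By reciprocity,
\[ \frac{\ov{m_\omega}}{n_\omega}\equiv\frac{\ov{p_\omega\lambda}}{n_\omega}\equiv-\frac{\ov{p_\omega n}}{\lambda}-\frac{\ov{\lambda n_\omega}}{p_\omega}+\frac1{p_\omega\lambda n_\omega}\md1. \]
Omitting the last term changes the sum over $n$ by $O(H\log B)$. The remaining sum is
\[ \ssum{n\in I\\(n,\lambda)=1}\Psi(n)\,\e\Big(\frac{h^*\ov{rn}}{\lambda}\Big),\qquad h^*:=-h\sum_\omega(-1)^{|\omega|}\frac r{p_\omega}, \]
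where $|\Psi|\le1$ and $\Psi$ has period $r$. In the sum over $\omega$, the term $\omega=0$ is the only one not divisible by $p$. So $0<|h^*|\ll Hr$. We split $n$ into classes modulo $r$, apply Lemma~\ref{lem:weil}, and sum over $p$ and $\lambda$. Since $r\ll H^{4\cdot2^k}$, we obtain
\[ \cR(t)\ll B^2H^{-3}+H^{5+6\cdot2^k}B^{3/2+\ee}\ll B^2H^{-3}+B^{7/4+\ee}\ll B^2/H. \]
By~\eqref{eq:holder} it follows that $S_j\ll B^{2+\ee}H^{-2^{-k}}$. Then~\eqref{eq:TK} gives $S\ll B^{2+\ee}H^{-2^{-k}}\ll B^{2-c_k}$, which proves Theorem~\ref{thm:fractions}.

\section{Convolutions in arithmetic progressions}\label{sec:convo}

In this section we prove Theorem~\ref{thm:balanced}. We may assume that $Q$ is large. Let
\[ \cQ:=\{q\sim Q:\ P^-(q)>Q^{1/10}\}. \]

\begin{prop}\label{prop:variance}
There are absolute constants $c,C>0$ for which the following holds. Let $1\le E\le Q^c$, $0<|a|\le E$ and $Q/E\le M\le QE$. Let $(\xi_q)$ and $(\beta_n)$ be bounded by $1$ and supported on $\cQ$ and $[Q/E,QE]$ respectively, and suppose that $\sum_n\beta_n=0$. Put
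\[ \beta(m;q):=\sum_{mn\equiv a\md q}\beta_n,\qquad G(m):=\sum_q\xi_q\beta(m;q). \]
Then
\[ \sum_{m\sim M}|G(m)|^2\ll E^CQ^{3-c}. \]
\end{prop}

\subsection{First reductions}

\begin{proof}[Proof that Proposition~\ref{prop:variance} implies Theorem~\ref{thm:balanced}]
By the divisor bound, the terms with $m\le Q^{1-3\eta}$ or $n\le Q^{1-3\eta}$ contribute $O(Q^{2-2\eta+\ee})$, so we may suppose that $\alpha$ and $\beta$ vanish there. Let $\sigma:=\sum\beta_n$, $N':=\lfloor Q^{1+4\eta}\rfloor$ and
\[ \beta'_n:=\beta_n-\frac{\sigma}{N'}\one_{n\sim N'}. \]
This sequence satisfies the hypotheses of Proposition~\ref{prop:variance} with $E=Q^{5\eta}$. For $q\in\cQ$ we have
\[ \frac1{\varphi(q)}\sum_{(n,q)=1}\beta_n=\frac\sigma q+O(Q^{\eta-1/10}). \]
If $\eta$ is small and $(m,q)=1$, it follows that
\[ \sum_{mn\equiv a\md q}\beta_n-\frac1{\varphi(q)}\sum_{(n,q)=1}\beta_n=\beta'(m;q)+O(Q^{-3\eta}). \]
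Since $(a,q)=1$, the integers $m$ with $(m,q)>1$ do not contribute to $\Delta(\alpha*\beta;q,a)$, and they have $\beta'(m;q)=0$. Hence for suitable $\xi_q$ of modulus $1$,
\[ \sum_{q\in\cQ}|\Delta(\alpha*\beta;q,a)|=\sum_m\alpha_m\sum_{q\in\cQ}\xi_q\beta'(m;q)+O(Q^{2-2\eta}). \]
By dyadic subdivision, Cauchy--Schwarz and Proposition~\ref{prop:variance}, the double sum is
\[ \ll(Q^{1+\eta}Q^{5C\eta}Q^{3-c})^{1/2}\log Q. \]
This is $O(Q^{2-\eta})$ if $\eta$ is small enough.
\end{proof}

We turn to the proof of Proposition~\ref{prop:variance}. With $c_{10}$ as in Theorem~\ref{thm:fractions}, we take
\[ c:=c_{10}/10^5,\qquad V:=\lfloor Q^{c_{10}/100}\rfloor,\qquad U:=150VE^3. \]
Then $U\le V^2$, and every non-zero integer of absolute value at most $U$ is coprime to every element of $\cQ$. We write $A_1\pll A_2$ to mean $|A_1|\ll E^{O(1)}Q^\ee A_2$, where the exponent of $E$ is absolute. For example, $\beta(m;q)\pll1$ for $q\in\cQ$ and every integer $m$. We fix a smooth function $w$ with $\one_{[1/2,2]}\le w\le\one_{[1/3,3]}$.

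\subsection{Applying the dispersion method}

Let $F_m(q):=\xi_q\beta(m;q)$, which vanishes unless $(m,q)=1$. For $M/3\le m\le3M$, orthogonality gives
\begin{equation}\label{eq:amplify}
\cS(m):=\sum_{\ell\sim V}\ \sum_{q'\equiv\ell q\md m}F_m(q)\ov{F_m(q')}=\frac1{\varphi(m)}\sum_{\chi\md m}\Big(\sum_{\ell\sim V}\chi(\ell)\Big)\Big|\sum_qF_m(q)\chi(q)\Big|^2,
\end{equation}
and also
\begin{equation}\label{eq:parseval}
\frac1{\varphi(m)}\sum_{\chi\md m}\Big|\sum_qF_m(q)\chi(q)\Big|^2=\sum_{q\equiv q'\md m}F_m(q)\ov{F_m(q')}\pll Q.
\end{equation}
For the principal character, the sum over $\ell$ is $V\varphi(m)/m+O(\tau(m))$.

Call a non-principal primitive character $\psi$ \emph{bad} if $|\sum_{\ell\le t}\psi(\ell)|>3V^{19/20}$ for some $t\le2V$. Its conductor then exceeds $V^{19/20}$. Moreover, its partial sum is at least $V^{19/20}$ in absolute value at one of the $O(V^{1/20})$ multiples of $V^{19/20}$ up to $2V$. By Lemma~\ref{lem:large}, for $V^{19/20}\le R\le3M$ the number of bad characters with conductor $\sim R$ is
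\[ \ll V^{1/20}(R^2V)^{1/9}\ll R^{2/5}. \]
So only $O(MV^{-1/2})$ integers $m\le3M$ are divisible by the conductor of a bad character. For every other $m$, M\"obius inversion shows that $\sum_{\ell\sim V}\chi(\ell)\ll\tau(m)V^{19/20}$ for all non-principal $\chi\md m$.

By~\eqref{eq:amplify} and~\eqref{eq:parseval}, the difference $\cS(m)-(V/m)|G(m)|^2$ is therefore $\pll QV^{19/20}$, except for $O(MV^{-1/2})$ values of $m$, where it is $\pll QV$. We deduce that
\begin{equation}\label{eq:dispersion}
\frac VQ\sum_{m\sim M}|G(m)|^2\pll\Big|\sum_mw\Big(\frac mM\Big)\cS(m)\Big|+Q^2V^{19/20}.
\end{equation}

\subsection{Switching to the complementary divisor}

Write $\ell q-q'=vm$ in the sum on the right of~\eqref{eq:dispersion}. The weight vanishes unless $v$ lies in
\[ \cV:=\Z\cap[V/(6E),\,12VE]. \]
There are $\pll Q^2V$ quadruples $(q,q',\ell,v)$ with $v\in\cV$ and $v\mid\ell q-q'$. For each of them we have
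\[ w\Big(\frac mM\Big)-w\Big(\frac{\ell q}{vM}\Big)\pll\frac1V. \]
We replace the first weight by the second, at a cost $\pll Q^2$, and separate $q$ from $\ell/v$ by Mellin inversion. We are led to sums
\[ \cS:=\sum_{q,q'\in\cQ}A(q,q')\ssum{\ell\sim V,\ v\in\cV\\\ell q\equiv q'\md v}\ov{\gamma(\ell,v)}\,\beta(m;q)\ov{\beta(m;q')},\qquad m=\frac{\ell q-q'}{v}, \]
with $|A|\le1$ and $|\gamma|\le1$. We shall prove, uniformly in $A$ and $\gamma$, that
\begin{equation}\label{eq:goalS}
\cS\pll Q^2V^{1-1/560}.
\end{equation}
By~\eqref{eq:dispersion} this gives $\sum_{m\sim M}|G(m)|^2\pll Q^3V^{-1/560}$, and Proposition~\ref{prop:variance} follows.

A prime dividing both $q$ and $q'$ divides $vm$, hence $m$, and then $\beta(m;q)=0$. So we may suppose that $A$ is supported on coprime pairs. Since $vm\equiv-q'\md q$, the congruence $mn\equiv a\md q$ holds if and only if
\[ qy-q'n=av \]
for some integer $y$. If $\beta_n\ne0$, then $y$ lies in $\cY:=[Q/(3E),3QE]$. Modulo $q'$ we have $vm\equiv\ell q$ and $av\equiv qy$. The congruence $mn'\equiv a\md{q'}$ is therefore equivalent to $\ell n'\equiv y\md{q'}$.

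For arbitrary $X=(q,q')$ and $Y=(n,y)$ in $\Z^2$, let $\det(X,Y):=qy-q'n$. If $q'\in\cQ$, $y\in\cY$ and $\det(X,Y)=av$ with $v\in\cV$, define
\begin{equation}\label{eq:kernel}
\cK(X,Y):=\ssum{\ell\sim V\\\ell q\equiv q'\md v}\gamma(\ell,v)\sum_{\ell n'\equiv y\md{q'}}\beta_{n'}.
\end{equation}
In all other cases put $\cK(X,Y):=0$. Since $(q',\ell v)=1$, each congruence in~\eqref{eq:kernel} defines at most one residue class, and so $\cK(X,Y)\pll1$. We have shown that
\[ \cS=\sum_{X,Y}A(X)\beta_n\ov{\cK(X,Y)}. \]

\subsection{Cycles of length four}

Only $\pll Q^2$ vectors $Y$ contribute to the last sum. By Cauchy--Schwarz,
\[ |\cS|^2\pll Q^2\sum_{X_1,X_2}|A(X_1)A(X_2)|\,\Big|\sum_Y\cK(X_1,Y)\ov{\cK(X_2,Y)}\Big|. \]
Writing $X_i=(q_i,q_i')$, we have
\[ y\det(X_1,X_2)=q_2'\det(X_1,Y)-q_1'\det(X_2,Y). \]
So the product $\cK(X_1,Y)\ov{\cK(X_2,Y)}$ vanishes unless $|\det(X_1,X_2)|\le U$. As $X_1$ is primitive, this determinant fixes $X_2$ up to a multiple of $X_1$. There remain $\pll Q^2V$ pairs $(X_1,X_2)$, and a second application of Cauchy--Schwarz gives
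\begin{equation}\label{eq:ST}
|\cS|^4\pll Q^6V\cT,\qquad \cT:=\ssum{X_1=(q,q')\\q'\in\cQ,\ (q,q')=1}w\Big(\frac q{q'}\Big)\sum_{X_2\in\Z^2}\Big|\sum_Y\cK(X_1,Y)\ov{\cK(X_2,Y)}\Big|^2.
\end{equation}
Here we have dropped the condition $q\in\cQ$ by positivity. To prove~\eqref{eq:goalS}, it suffices to show that
\begin{equation}\label{eq:goalT}
\cT\pll Q^2V^{3-1/140}.
\end{equation}

Expand the square, so that $\cT$ becomes a sum over $X_1,X_2,Y_1,Y_2$. Complete $X_1=(q,q')$ to a basis of $\Z^2$ by the vector $(s,s')$ with
\[ qs'-q's=1,\qquad1\le s'\le q'. \]
Let $\bx_1=(1,0)$, $\bx_2$, $\by_1$, $\by_2$ be the coordinates of $X_1,X_2,Y_1,Y_2$ in this basis. With $\br:=(q,s)$ and $\br':=(q',s')$, this means that
\[ X_i=(\bx_i\cdot\br,\ \bx_i\cdot\br'),\qquad Y_j=(\by_j\cdot\br,\ \by_j\cdot\br'). \]
The second entries of $\bx_2$ and $\by_j$ are $\det(X_1,X_2)$ and $\det(X_1,Y_j)$. In a non-zero term these are at most $U$ in absolute value, and the first entries are then at most $U+3E\le2U$ in absolute value.

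Put $\fc:=(\bx_2,\by_1,\by_2)$. We call the pair $(\fc,\br')$ \emph{admissible} if the following conditions hold for $i,j\in\{1,2\}$:
\begin{itemize}
\item the entries of $\fc$ are at most $2U$ in absolute value, and $\det(\bx_i,\by_j)=av_{ij}$ with $v_{ij}\in\cV$;
\item $1\le s'\le q'$, the integers $s'$ and $q'$ are coprime, $q_i':=\bx_i\cdot\br'\in\cQ$ and $y_j:=\by_j\cdot\br'\in\cY$.
\end{itemize}
Given $\br'$ and the second entry of any one of $\bx_2,\by_1,\by_2$, there are $\pll1$ choices for its first entry. So each of these vectors has $\pll V$ choices, and there are $\pll Q^2V^3$ admissible pairs.

Fix an admissible pair, and let $W:=v_{11}v_{12}v_{21}v_{22}\le U^4$. The only variable left is $q$, which is subject to $qs'\equiv1\md{q'}$. Since $(q',W)=1$, the congruence $q\equiv b\md W$ implies
\[ \br\equiv\br(b):=\big(b,\ (bs'-1)\ov{q'}\big)\md W. \]
In that case $\cK(X_i,Y_j)$ is equal to
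\[ \kappa_{ij}(b):=\ssum{\ell\sim V\\\ell\,\bx_i\cdot\br(b)\equiv q_i'\md{v_{ij}}}\gamma(\ell,v_{ij})\sum_{\ell n'\equiv y_j\md{q_i'}}\beta_{n'}. \]
This is $\pll1$, and depends on $b$ only modulo $v_{ij}$. Writing $\Phi:=\kappa_{11}\ov{\kappa_{21}}\,\ov{\kappa_{12}}\kappa_{22}$, we obtain
\[ \cT=\sum_{(\fc,\br')}\ \sum_{b\md W}\Phi(b)\ssum{q\equiv\ov{s'}\md{q'}\\q\equiv b\md W}w\Big(\frac q{q'}\Big), \]
where the outer sum is over admissible pairs. By Poisson summation, the inner sum equals
\[ \frac1W\sum_{h\in\Z}\widehat w\Big(\frac hW\Big)\e\Big(\frac{h\ov{Ws'}}{q'}+\frac{hb\ov{q'}}W\Big). \]
We write $\cT=\cT_0+\cT_1$, where $\cT_0$ is the contribution of $h=0$.

\subsection{Evaluation of $\cT_1$}

By the rapid decay of $\widehat w$, the terms with $|h|>WV$ contribute $\pll Q^2$. In the others, open the four factors $\kappa_{ij}$, with summation variables $\ell_{ij}$ and $n'_{ij}$, and write
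\[ \ell_{ij}n'_{ij}=y_j+t_{ij}q_i',\qquad|t_{ij}|\le U. \]
Fix $\fc$, $h$, $b$, the $\ell_{ij}$, the $t_{ij}$, and the classes of $q'$ and $s'$ modulo $W$. There are $O(U^{31})$ choices in all. They determine the factor $\e(hb\ov{q'}/W)$, and whether the four congruences to the moduli $v_{ij}$ hold. Up to a bounded factor, what remains is a sum
\begin{equation}\label{eq:tenforms}
\ssum{1\le s',q'\le2Q\\(Ws',q')=1}\e\Big(\frac{h\ov{Ws'}}{q'}\Big)\prod_{\nu=1}^{10}f_\nu(L_\nu(s',q')),\qquad|f_\nu|\le1.
\end{equation}
The ten linear forms are
\[ q',\quad s',\quad q'-s',\quad q_2',\quad y_1,\quad y_2,\quad\text{and the four forms}\quad y_j+t_{ij}q_i'. \]
The first six functions express admissibility and the residue classes of $q'$ and $s'$. The last four are $u\mapsto\beta_{u/\ell_{ij}}$ or their conjugates, interpreted as $0$ if $\ell_{ij}\nmid u$.

Take $Ws'$ and $q'$ as new variables. Each $WL_\nu$ is a linear form in these, with integer coefficients $O(U^6)$. The divisibility of the first variable by $W$ can be included in one of the ten functions. Also $0<|h|\le U^5$. Theorem~\ref{thm:fractions}, with $k=10$ and $B=2QW$, shows that~\eqref{eq:tenforms} is $O(U^8Q^{2-c_{10}})$. Since $U^{39}\le V^{78}\le Q^{c_{10}}$, we conclude that
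\begin{equation}\label{eq:T1}
\cT_1\pll Q^2.
\end{equation}

\subsection{The main terms}

It remains to bound
\[ \cT_0=\widehat w(0)\sum_{(\fc,\br')}\frac1W\sum_{b\md W}\Phi(b). \]
We abbreviate
\[ v:=v_{11},\qquad y:=y_1,\qquad W':=v_{12}v_{21}v_{22},\qquad g:=(v,W'),\qquad D:=V^{1/140}. \]
Write $\by_1=(u_1,av)$ and $\bx_2=(u_2,d)$. Then $y=u_1q'+avs'$. So $(y,q')=1$, and the triple $(q',v,y)$ determines $s'$ and $\by_1$.

\subsubsection*{Large common factors}

We have $av_{21}=u_2av-du_1$, so that $(v,v_{21})$ divides $du_1$. Also $(v,u_1)=(v,y)$. Hence
\[ g\le(v,dv_{12}v_{22})\,(v,y). \]
If $g>D^2$, we are therefore in one of the following three cases.
\begin{enumerate}[(a)]
\item $d=0$. There are $\pll Q^2V^2$ such admissible pairs.
\item $d\ne0$ and $(v,dv_{12}v_{22})>D$. The vectors $\br',\bx_2,\by_2$ determine the non-zero integer $dv_{12}v_{22}$. Once they are fixed, there are $\pll V/D$ choices for $v$, hence for $\by_1$.
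\item $(v,y)>D$. There are $\pll Q^2V/D$ such triples $(q',v,y)$, and for each of them $\pll V^2$ choices for $\bx_2$ and $\by_2$.
\end{enumerate}
In total, the pairs with $g>D^2$ contribute $\pll Q^2V^3/D$ to $\cT_0$.

\subsubsection*{Small common factors}

Suppose that $g\le D^2$. Let $b$ run over the $v$ classes modulo $W$ which are congruent to a given $b_0$ modulo $W'$. Then $\kappa_{12}$, $\kappa_{21}$ and $\kappa_{22}$ stay constant, while $b$ falls $g$ times in each class modulo $v$ that is congruent to $b_0$ modulo $g$. The congruence in $\kappa_{11}(b)$ is $\ell b\equiv q'\md v$. It forces $(\ell,v)=1$ and then determines $b$ modulo $v$. So the mean value of $\kappa_{11}(b)$ is either $0$ or of the form $(g/v)T_{v,g,\rho}(q',y)$ for some class $\rho\md g$, where
\[ T_{v,g,\rho}(q',y):=\ssum{\ell\sim V,\ (\ell,v)=1\\\ell\equiv\rho\md g}\gamma(\ell,v)\sum_{\ell n'\equiv y\md{q'}}\beta_{n'}. \]
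We sum trivially over $\bx_2$ and $\by_2$, and note that $\cY$ meets each class modulo $q'$ at most $\pll1$ times. This gives
\begin{equation}\label{eq:T0}
\cT_0\pll\frac{Q^2V^3}D+VD^2\sum_{v\in\cV}\ \sum_{g\le D^2}\ \sum_{\rho\md g}\ \sum_{q'\in\cQ}\ \ssum{y\md{q'}\\(y,q')=1}|T_{v,g,\rho}(q',y)|.
\end{equation}

Fix $v,g,\rho$, and let $\gamma_\ell$ denote the coefficient of $\ell$ in $T=T_{v,g,\rho}$. It does not depend on $q'$. By orthogonality,
\begin{equation}\label{eq:T2}
\ssum{y\md{q'}\\(y,q')=1}|T(q',y)|^2=\frac1{\varphi(q')}\sum_{\chi\md{q'}}\Big|\sum_\ell\gamma_\ell\chi(\ell)\Big|^2\Big|\sum_n\beta_n\chi(n)\Big|^2.
\end{equation}
The hypothesis $\sum\beta_n=0$ gives $\sum_{(n,q')=1}\beta_n\pll Q^{9/10}$. So the principal character contributes $\pll V^2Q^{4/5}\pll Q$.

Every other character has conductor greater than $Q^{1/10}$, and agrees on $[1,2V]$ with the primitive character inducing it. Consider the moduli $q'\in\cQ$ for which one of these characters has $|\sum\gamma_\ell\chi(\ell)|\ge V^{19/20}$. By Lemma~\ref{lem:large}, their number is
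\[ \ll\sum_R\frac QR(R^2V)^{1/9}\ll Q^{14/15}\le Q/V, \]
where $R$ runs over the values $2^iQ^{1/10}\le2Q$ with $i\ge0$. For these moduli we use the trivial bound $T\pll V$. For the remaining ones, \eqref{eq:T2} is $\pll QV^{19/10}$, because
\[ \frac1{\varphi(q')}\sum_{\chi\md{q'}}\Big|\sum_n\beta_n\chi(n)\Big|^2\pll Q. \]
By Cauchy--Schwarz, the sum over $q'$ and $y$ in~\eqref{eq:T0} is therefore $\pll Q^2V^{19/20}$. Hence
\[ \cT_0\pll Q^2V^3\big(D^{-1}+D^6V^{-1/20}\big)\pll Q^2V^{3-1/140}. \]
With~\eqref{eq:T1} this proves~\eqref{eq:goalT}, and so Proposition~\ref{prop:variance} and Theorem~\ref{thm:balanced}.

\section{Application to primes in arithmetic progressions}\label{sec:primes}

In this section we prove Theorem~\ref{thm:main}. The integer $a\ne0$ is fixed, and all moduli in sums of $\Delta(f;q,a)$ are understood to be coprime to it. We put
\[ \cL:=\log x,\qquad z:=\exp\big(\cL/(\log\cL)^{3/2}\big), \]
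and let $\vartheta$ be the indicator function of the positive integers with no prime factor $\le z$.

\subsection{Known equidistribution estimates}

We call a sequence $(\beta_n)$ \emph{regular of length $N$} if it is supported on the integers $n\in[N,2N]$ with $\vartheta(n)=1$, if $|\beta_n|\le\tau(n)^{O(1)}$, and if it satisfies the Siegel--Walfisz condition
\begin{equation}\label{eq:SW}
\Delta(\beta\one_{(\cdot,d)=1};q,b)\ll_AN\tau(d)^{O(1)}(\log N)^{-A}\qquad(A>0,\ \ d,q\ge1,\ \ (b,q)=1).
\end{equation}

\begin{lemma}\label{lem:known}
For each $\epsilon_0>0$ there is $\delta_1>0$ such that, for all fixed $A,B>0$ and $x^{1/2}\cL^{-B}\le Q\le x^{1/2+\delta_1}$, the bound
\[ \sum_{q\sim Q}|\Delta(f;q,a)|\ll x\cL^{-A} \]
holds in each of the following cases.
\begin{enumerate}[\rm(i)]
\item The function $f$ is the convolution of two regular sequences of lengths $M,N$, with $MN=x$ and $x^{\epsilon_0}\le N\le x^{1/6-\epsilon_0}$.
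\item It is the convolution of three regular sequences of lengths $K,L,M\ge x^{\epsilon_0}$, with $KLM=x$ and
\[ KL\ge x^{1/2+\epsilon_0},\qquad K\le L,\qquad K^2L^3\le x^{3/2-\epsilon_0},\qquad K^4L^3\le x^{2-\epsilon_0}. \]
\item It is the convolution of three regular sequences of lengths $K,L,M\ge x^{\epsilon_0}$, with $KLM=x$ and
\[ x^{1/2+\epsilon_0}\le KL\le x^{3/5},\qquad K\le x^{1/2-\epsilon_0},\qquad KL^4\le x^{5/4}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
These are published results, specialized to $Q$ near $x^{1/2}$. Case~(i) is due to Fouvry~\cite[Corollaire~1]{F87} (see also~\cite[Theorem~3]{BFI1}), in the range
\[ x^{\ee-1}Q^2<N<x^{5/6-\ee}Q^{-4/3}. \]
Case~(ii) is contained in~\cite[Theorem~3]{BFI2}, whose conditions are
\[ Qx^\ee<KL,\qquad K^2L^3<Qx^{1-\ee},\qquad K^4L^2(K+L)<x^{2-\ee}. \]
Case~(iii) is contained in~\cite[Proposition~8.3]{Ma}, whose conditions are
\[ Qx^\ee<KL<x^{153/224-10\ee}Q^{-1/7},\qquad K<x^{1-\ee}/Q,\qquad KL^4<x^{57/32-10\ee}/Q. \]
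Note that $\frac{153}{224}-\frac1{14}>\frac35$ and $\frac{57}{32}-\frac12>\frac54$.
\end{proof}

We also need the theorem of Friedlander and Iwaniec~\cite{FI} on the ternary divisor function, in the form given in~\cite[Lemma~2]{BFI2}.

\begin{lemma}\label{lem:tau3}
There is an absolute $\delta_0>0$ such that, if $M_1M_2M_3\le x$, $q\le x^{1/2+\delta_0}$ and $(b,q)=1$, then
\[ \Delta(\one_{[1,M_1]}*\one_{[1,M_2]}*\one_{[1,M_3]};q,b)\ll x^{1-\delta_0}/q. \]
\end{lemma}

With $\eta$ as in Theorem~\ref{thm:balanced}, we fix
\[ \epsilon_0:=\min(1,\eta,\delta_0)/1000,\qquad\delta:=\min(\epsilon_0,\delta_1(\epsilon_0))/2. \]

\subsection{Combinatorial decomposition}

By the Bombieri--Vinogradov theorem we need only consider $q\sim Q$ with $x^{1/2}\cL^{-B}\le Q\le x^{1/2+\delta}$. By Theorem~\ref{thmB} with $\nu=\delta$, we may also suppose that $q$ has no divisor in $(x^{3\delta},x^{1/12}]$. Let $\cQ^*$ be the set of such $q\sim Q$. Every $q\in\cQ^*$ factors as
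\begin{equation}\label{eq:q0q1}
q=q_0q_1,\qquad q_0\le x^{3\delta},\qquad P^-(q_1)>x^{1/12}.
\end{equation}
Indeed, each prime factor of $q$ up to $x^{1/12}$ is at most $x^{3\delta}$. If their product exceeded $x^{3\delta}$, a partial product would lie in $(x^{3\delta},x^{6\delta}]$.

By partial summation and Lemma~\ref{lem:trivial}, it is enough to prove that
\[ \sum_{q\in\cQ^*}|\Delta(\Lambda\vartheta\one_{[1,y]};q,a)|\ll_Ax\cL^{-A} \]
uniformly for $y\le x$. We use Heath-Brown's identity~\cite{HB}: for $n\le x$,
\[ \Lambda(n)=\sum_{j=1}^7(-1)^{j-1}\binom7j\ssum{m_1\cdots m_jn_1\cdots n_j=n\\m_1,\dots,m_j\le x^{1/7}}\mu(m_1)\cdots\mu(m_j)\log n_1. \]
As $\vartheta$ is completely multiplicative, it can be attached to each variable. Let $\Theta:=\cL^{-A'}$ with $A'$ large, and localize each variable in an interval $[N_i,(1+\Theta)N_i)$ with $N_i\ge1$. Keep the boxes with $\Theta x\le\prod N_i\le y$. In each of them, drop the condition $n\le y$ and replace $\log n_1$ by its value at the left endpoint.

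The first two changes affect only $O(\Theta x)$ integers $n$, and the third alters the value at each $n$ by $O(\Theta\tau_{14}(n))$. By Lemma~\ref{lem:trivial} the total cost is $\ll\Theta^{1/2}x\cL^{O(1)}$, where the exponent of $\cL$ is absolute. The number of boxes is $\cL^{O_{A'}(1)}$. It therefore suffices to show, for every $A$, that
\begin{equation}\label{eq:goalf}
\sum_{q\in\cQ^*}|\Delta(f;q,a)|\ll x\cL^{-A},\qquad f=f_1*\dots*f_r,\quad r\le14.
\end{equation}
Here $f_i$ is the restriction of $\vartheta$ or $\mu\vartheta$ to a subinterval of $[N_i,(1+\Theta)N_i)$, the function $\mu\vartheta$ occurs only if $N_i\le x^{1/7}$, and $X:=\prod N_i$ lies in $[\Theta x,x]$. We write $N_i=X^{\nu_i}$, and shall apply Lemma~\ref{lem:known} with $X$ in place of $x$.

Each $f_i$ with $\nu_i\ge\epsilon_0/14$ satisfies~\eqref{eq:SW}. To see this, write $n=pk$, where $p>z$ is the largest prime factor of $n$. The terms with $p\mid kd$ contribute $O(N_i\tau(d)/z)$. For each $k\le2N_i/z$, the Siegel--Walfisz theorem bounds the remaining discrepancy by $O_A(N_ik^{-1}(\log z)^{-A})$, and we sum over $k$. By fixing all variables except the longest, we deduce that the convolution of any subfamily of the $f_i$ with $\sum\nu_i\ge\epsilon_0$ is regular.

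\subsection{Splitting cases}

\subsubsection{The balanced case}

Suppose that some subsum of the $\nu_i$ lies in $[\frac12-4\epsilon_0,\frac12+4\epsilon_0]$. Then $f=\alpha*\beta$, where $\alpha$ and $\beta$ are regular of lengths at most $X^{1/2+4\epsilon_0}$. For $q$ as in~\eqref{eq:q0q1},
\begin{equation}\label{eq:split}
\Delta(f;q,a)=\ssum{b_1,b_2\md{q_0}\\b_1b_2\equiv a\md{q_0}}\Delta(\alpha^{(b_1)}*\beta^{(b_2)};q_1,a)+\frac{\Delta(f\one_{(\cdot,q_1)=1};q_0,a)}{\varphi(q_1)},
\end{equation}
where the superscripts denote restriction to residue classes modulo $q_0$.

For each $q_0,b_1,b_2$ we apply Theorem~\ref{thm:balanced} with $Q/q_0\ge x^{1/2-4\delta}$ in place of $Q$, after dividing the sequences by $O(x^\ee)$. The first term of~\eqref{eq:split} contributes in all
\[ \ll x^{6\delta+\ee}Q^{2-\eta}\ll x^{1-\eta/4}. \]
In the second term, removing the condition of coprimality to $q_1$ costs $O(x^{11/12+3\delta+\ee})$ in all. What is left is
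\[ \ll\cL\sum_{q_0\le x^{3\delta}}|\Delta(\alpha*\beta;q_0,a)|\ll x\cL^{-A}, \]
by the Bombieri--Vinogradov theorem for convolutions~\cite[Theorem~17.4]{IK}. This proves~\eqref{eq:goalf} in the balanced case, which we exclude from now on.

\subsubsection{A short factor}

If some subsum of the $\nu_i$ lies in $[\epsilon_0,\frac16-\epsilon_0]$, then Lemma~\ref{lem:known}(i) applies. Otherwise the exponents smaller than $\epsilon_0$ have sum smaller than $\epsilon_0$, and we may number the others so that
\[ \nu_1\ge\dots\ge\nu_j>\tfrac16-\epsilon_0,\qquad1-\epsilon_0<\nu_1+\dots+\nu_j\le1. \]
The functions $f_1,\dots,f_j$ do not involve $\mu$. Any three of these exponents have sum greater than $\frac12-3\epsilon_0$. Since the balanced case is excluded, their sum is in fact greater than $\frac12+4\epsilon_0$. In particular $j\le5$.

\subsubsection{Four or five long factors}

If $j=5$, then $\nu_3+\nu_4+\nu_5\le\frac35$ and $\nu_5\le\frac15$. Lemma~\ref{lem:known}(iii) applies with $K=N_3N_4$ and $L=N_5$.

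If $j=4$, put $\sigma:=\nu_2+\nu_3$. There are three possibilities.
\begin{enumerate}[(a)]
\item If $\sigma\le\frac25$, then $\nu_4\le\frac15$, and Lemma~\ref{lem:known}(iii) applies with $K=N_2N_3$ and $L=N_4$.
\item If $\frac25<\sigma<\frac12-4\epsilon_0$, then
\[ \tfrac12+3\epsilon_0<\nu_1+\nu_4<\tfrac35,\qquad\nu_1<\tfrac{13}{30}+\epsilon_0,\qquad\nu_1+4\nu_4\le1-\sigma+\tfrac32\sigma\le\tfrac54. \]
Lemma~\ref{lem:known}(iii) applies with $K=N_1$ and $L=N_4$.
\item If $\sigma>\frac12+4\epsilon_0$, we use $2\nu_2+\nu_3\le1-\nu_4\le\frac56+\epsilon_0$ and $\nu_3\le\nu_2$ to get
\[ 2\nu_3+3\nu_2\le\tfrac53\big(\tfrac56+\epsilon_0\big)<\tfrac32-\epsilon_0,\qquad4\nu_3+3\nu_2\le\tfrac73\big(\tfrac56+\epsilon_0\big)<2-\epsilon_0. \]
Lemma~\ref{lem:known}(ii) applies with $K=N_3$ and $L=N_2$.
\end{enumerate}

\subsubsection{At most three long factors}

Suppose finally that $j\le3$. The fundamental lemma of the sieve~\cite[Lemma~6.3]{IK} provides weights $|\lambda_d^\pm|\le1$, supported on $d\le X^{\epsilon_0}$, such that
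\[ \lambda^-*1\le\vartheta\le\lambda^+*1,\qquad\sum_d\frac{\lambda_d^\pm}d=\prod_{p\le z}\Big(1-\frac1p\Big)+O_A(\cL^{-A}). \]
For $i\le j$, let $f_i^\pm$ be obtained from $f_i$ by replacing $\vartheta$ with $\lambda^\pm*1$. Put $F:=f_1*\dots*f_j$ and $F^+:=f_1^+*\dots*f_j^+$. Let $F^\flat$ be the sum of the $j$ functions obtained from $F^+$ by replacing one factor $f_i^+$ with $f_i^+-f_i^-$. Then
\[ 0\le F^+-F\le F^\flat,\qquad\sum_nF^\flat(n)\ll_AN_1\cdots N_j\cL^{-A}. \]
Both $F^+$ and $F^\flat$ are sums of $O(X^{3\epsilon_0})$ bounded multiples of dilates of the functions in Lemma~\ref{lem:tau3}, which we apply with $2x$ in place of $x$. Uniformly for $q\sim Q$ and $(b,q)=1$, we obtain
\begin{align*}
|\Delta(F;q,b)|&\le|\Delta(F^+;q,b)|+|\Delta(F^\flat;q,b)|+\frac2{\varphi(q)}\sum_nF^\flat(n)\\
&\ll\frac{x^{1-\delta_0+3\epsilon_0}+N_1\cdots N_j\cL^{-A}}{\varphi(q)}.
\end{align*}
The convolution of the remaining factors of $f$ has $\ell^1$-norm $\ll X/(N_1\cdots N_j)\le X^{\epsilon_0}$. Summing over its support and over $q\sim Q$ gives~\eqref{eq:goalf}. This completes the proof of Theorem~\ref{thm:main}.

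\end{document}
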